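\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\dR}{\mathrm{dR}}
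\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\End}{\mathrm{End}}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\what}[1]{\widehat{#1}}
\newcommand{\Kbar}{\overline{K}}

\begin{document}

\title{On Lie algebras arising from $p$-adic local systems\\ and Hilbert irreducibility over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$, $X$ a smooth rigid analytic variety over $K$ and $\LL$ a $p$-adic local system on $X$. Two groups act on the stalk at a classical point $y$: the Galois group of $y$, and the fundamental group of a small neighborhood of $y$. We prove that their images have the same Lie algebra for all $y$ outside a nowhere dense subset of $X(\C_p)$. If $[K:\Q_p]$ is large in terms of the rank of $\LL$, this also holds for almost all $y\in X(K)$. No Hodge--Tate or de Rham condition is needed. As an application, we prove that in any family of abelian varieties over a number field, the fibers with non-generic Galois image are $p$-adically nowhere dense. This holds for every $p$, without any bound on the degrees of the points.
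\end{abstract}

\section*{Introduction}
By a theorem of Sen (\cite[Theorem~11]{Sen}), the Lie algebra of inertia in a $p$-adic Galois representation is the smallest rational subspace containing Sen's operator. Ohkubo (\cite{Ohk}) extended this to imperfect residue fields by means of the $d+1$ operators of Brinon (\cite{Bri}). He proposed to study the image of a fundamental group through its decomposition groups. Relative forms of Sen's theory, with operators in the Lie algebra of the image, have since been developed by He (\cite{He}) and Rodr\'iguez Camargo (\cite{RC}). This leaves the question of how much of the image is seen by the decomposition group of one closed point. Over a number field, Serre's form of Hilbert's irreducibility theorem (\cite[\S~10.6]{Ser}) gives points that see all of it. A $p$-adic field is not Hilbertian, and finite covers give no information, since they split near a point after a finite extension of scalars. We prove that Hilbert's theorem nevertheless holds over $p$-adic fields, locally and at the level of Lie algebras, for an arbitrary $p$-adic local system (Theorem~\ref{thm:main}). In particular, on a small polydisc, Ohkubo's Lie algebra at the Gauss point is already generated by Sen's single operator at a general classical point (Corollary~\ref{cor:Sen}).

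The good points contain all algebraic points of a dense \emph{open} subset of $X(\C_p)$, so the theorem controls points of unbounded degree. We use this to show that the points where the Galois image of an abelian scheme over a number field drops are $p$-adically nowhere dense (Theorem~\ref{thm:ab}). The existence of Galois generic points is due to Serre and Noot (\cite{Noo}). On curves, Cadoret and Tamagawa (\cite{CT}) proved finiteness of the other points in bounded degree. Maulik and Poonen (\cite{MP}) proved nowhere density for the jumping locus of the Picard number, in the case of good reduction. We say nothing about a prescribed fiber, so the Mumford--Tate conjecture itself is not settled here.

Our use of a finite dimensional $\Q_p$-space of analytic functions is taken from \cite{MP}, where the functions are crystalline periods. For de Rham local systems such periods are provided by Shimizu's monodromy theorem (\cite{Shi}); see also Howe and Klevdal (\cite{HK}) for period maps and modifications in that case. Cadoret and Stix have also studied the $p$-adic sparsity of non-generic points, and we have not been able to compare their statements with ours. A general local system has no crystalline periods. We obtain a substitute by modifying it until its Higgs field vanishes (\S~\ref{sec:RH}). An estimate at Gauss points, where the residue field is imperfect, then shows that the modified system is locally constant (\S~\ref{sec:gauss}).

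\subsection*{Notation}
Let $K$ be a finite extension of $\Q_p$, and put $C:=\C_p=\what{\Kbar}$, with $|p|=p^{-1}$. We write $G_E$ for the absolute Galois group of a field $E$, and $I_E$ for the inertia group if $E$ is a complete valued field. We use Fontaine's rings $B_{\dR}^+\ni t$ and $B_e=B_{\mathrm{cris}}^{\varphi=1}$, and the pro-\'etale sheaves $\what{\oo}$, $\BB_e$, $\BB_{\dR}$, $\oo\BB_{\dR}$ (\cite{Sch1}, \cite{KL}). The last one is completed for its filtration as in \cite{DLLZ}.

A \emph{local system} is an \'etale $\Q_p$-local system admitting a $\Z_p$-lattice, and $\rho$ denotes its monodromy representation. A \emph{polydisc} is a closed unit polydisc $D$ with coordinates $T_1,\dots,T_d$. We put $\partial_i:=\partial/\partial T_i$. To \emph{shrink} $D$ is to pass to a smaller concentric polydisc and rescale the coordinates. If $D$ is defined over $K$, its center gives $\pi_1(D)=\pi_1(D_C)\rtimes G_K$. Any finite \'etale cover of $D$ splits after we shrink $D$ and enlarge $K$.

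\section{Some estimates at Gauss points}\label{sec:gauss}
In this section, $D$ is a polydisc over $C$. Put $R:=C\langle T_1,\dots,T_d\rangle$, and let $F$ be the completion of its fraction field for the Gauss norm. The residue field of $F$ is $\overline{\mathbb{F}}_p(T_1,\dots,T_d)$. Let $\oo$ be the integer ring of the completed algebraic closure $\what{\overline{F}}$. We fix a compatible system of $p$-power roots of unity. Each $f\in F^{\times}$ then has a Kummer character $\kappa_f:G_F\to\Z_p$. We put $\kappa_i:=\kappa_{T_i}$.

\begin{lem}[{\cite[Proposition~1]{Ax}}]\label{lem:Ax}
Let $E/F$ be an algebraic extension, $n\in\Z$ and $u\in\what{\overline{F}}$. If $(g-1)u\in p^n\oo$ for all $g\in G_E$, then $u\in E+p^{n-2}\oo$.
\end{lem}

\begin{lem}\label{lem:dlog}
Let $f\in R^{\times}$, $u\in\oo$ and $n\ge 4$. Assume that
\[
p^2\kappa_f(g)\equiv (g-1)u\mod{p^n}\quad\text{for all }g\in G_F.
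\]
Then $a_i:=T_i\partial_if/f$ satisfies $|a_i|\le p^{4-n}$ for all $i$.
\end{lem}
\begin{proof}
On the torus $|T_1|=\dots=|T_d|=1$, the linear isomorphism $\Omega^1\cong R^1\nu_*\what{\oo}(1)$ sends $df/f$ to the Kummer class of $f$ (\cite[Lemma~3.24]{Sch2}). Hence there is $v\in\what{\overline{F}}$ with $\kappa_f(g)-\sum_ia_i\kappa_i(g)=(g-1)v$ for all $g\in G_F$. The left-hand side is integral. By Lemma~\ref{lem:Ax}, we may therefore take $v\in p^{-2}\oo$. With $w:=u-p^2v$, we obtain
\[
p^2\sum_ia_i\kappa_i(g)\equiv (g-1)w\mod{p^n}.
\]
Let $E:=F(T_1^{p^{-\infty}},\dots,T_d^{p^{-\infty}})$. The $\kappa_i$ vanish on $G_E$, so Lemma~\ref{lem:Ax} gives $w_0\in E$ with $w\equiv w_0\bmod p^{n-2}$. Choose $\gamma_i\in G_F$ with $\kappa_j(\gamma_i)=\delta_{ij}$. Then
\[
p^2a_i\equiv(\gamma_i-1)w_0\mod{p^{n-2}}.
\]
The monomials $T^b$ with $b\in(\Z[1/p]\cap[0,1))^d$ form an orthonormal $F$-basis of $E$, and they are eigenvectors of $\gamma_i$. The coefficient of $T^0$ in $(\gamma_i-1)w_0$ is zero. Hence $p^2a_i\equiv 0\bmod p^{n-2}$.
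\end{proof}

\begin{prop}\label{prop:const}
Let $\LL$ be a local system on $D$ such that $\LL\otimes\what{\oo}$ is a free $\what{\oo}$-module. Then $\LL$ becomes constant after we shrink $D$.
\end{prop}
\begin{proof}
Let $h$ be the rank and $\LL^+$ a lattice. Choose a basis of $\LL\otimes\what{\oo}$ whose value at the center is a basis of the stalk of $\LL^+$. Being a basis of $\LL^+\otimes\what{\oo}^+$ is an open condition, so we may assume that it holds on $D$. We may also assume $\rho\equiv 1\bmod p^7$. It suffices to prove the following claim:
\begin{quote}
If $n\ge 7$ and $\rho\equiv 1\bmod p^n$ on $D$, then $\rho\equiv 1\bmod p^{n+1}$ on the polydisc of radius $p^{-\delta}$, where $\delta:=p^{7-n}$.
\end{quote}
Indeed, $\sum_{n\ge 7}p^{7-n}\le 2$, so iterating the claim gives $\rho=1$ on the polydisc of radius $p^{-2}$.

Write $\rho=1+p^n\alpha$. Then $\alpha\bmod p^n$ is a homomorphism $\pi_1(D)\to\mathrm{M}_h(\Z/p^n)$. Since $R$ is factorial, each of its entries is the Kummer character modulo $p^n$ of some $f\in R^{\times}$ with $f(0)=1$.

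At the Gauss point, the chosen basis gives $S\in GL_h(\oo)$ with $\rho(g)g(S)=S$ for $g\in G_F$. In particular, $g(S)\equiv S\bmod p^n$. By Lemma~\ref{lem:Ax}, we can multiply $S$ on the right by an element of $GL_h(\oo_F)$ so that $S=1+p^{n-2}U$ with $U\in\mathrm{M}_h(\oo)$. The relation $\rho(g)g(S)=S$ now gives
\[
p^2\alpha(g)\equiv-(g-1)U\mod{p^n}.
\]
By Lemma~\ref{lem:dlog}, each of the units $f=\sum_If_IT^I$ above satisfies $|T_i\partial_if|\le p^{4-n}$ for all $i$. If $I$ has total degree $m\ge 1$, this implies $|f_I|\le mp^{4-n}$. Since $mp^{-\delta m}\le\delta^{-1}$, on the polydisc of radius $p^{-\delta}$ we have
\[
|f-1|\le p^{4-n}\delta^{-1}=p^{-3}.
\]
Thus $f$ is a $p$-th power there, so $\alpha\equiv 0\bmod p$. This proves the claim.
\end{proof}

The next lemma is needed only for Corollary~\ref{cor:Sen}.

\begin{lem}\label{lem:surj}
The group $G_F$ surjects onto every pro-$p$ quotient of $\pi_1(D)$.
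\end{lem}
\begin{proof}
By the Frattini argument and Kummer theory, it suffices to show the following: if $f\in R^{\times}$, $f(0)=1$ and $f=\phi^p$ with $\phi\in F$, then $\phi\in R$.

Choose an $\overline{\mathbb{F}}_p$-basis of $\overline{\mathbb{F}}_p(T)$ containing the monomials, and lift it to rational functions over $W(\overline{\mathbb{F}}_p)$. This gives an orthonormal basis of the $C$-Banach space $F$. Suppose $\phi\notin R$. Since $|\phi-1|<1$, we can write $\phi=r+au$, where $r\in R$, $|r-1|<1$, $a\in C$, $0<|a|<1$, $|u|=1$ and $\bar u\notin\overline{\mathbb{F}}_p[T]$. Up to terms of norm less than $|pa|$, the element $f-r^p\in R$ equals $a^pu^p+pau$. Divide by the larger of $a^p$ and $pa$, and reduce. We get $c_1\bar u^p+c_2\bar u\in\overline{\mathbb{F}}_p[T]$ for constants $(c_1,c_2)\neq(0,0)$. This is impossible, because $\overline{\mathbb{F}}_p[T]$ is integrally closed.
\end{proof}

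\section{Liu--Zhu's functor near a rational point}\label{sec:RH}
In this section, $D$ is a polydisc over $K$ with center $x$, $\LL$ is a local system on $D$, and $V:=\LL_x$. We first recall two known constructions.

Put $\cB:=\varprojlim_n(B_{\dR}^+/t^n)\what{\otimes}_KK\langle T\rangle$. This ring is $t$-torsion free and $t$-adically complete, and $\cB/t=C\langle T\rangle$. Hence it is noetherian. By \cite[Theorem~3.8]{LZ},
\[
M:=H^0(D_C,\LL\otimes\Fil^0\oo\BB_{\dR})
\]
is a finite projective $\cB$-module with a semi-linear $G_K$-action. The module $M[1/t]$ has a $G_K$-equivariant $B_{\dR}$-linear integrable connection $\nabla$, and there is a horizontal filtered isomorphism
\begin{equation}\label{eq:RH}
M\otimes_{\cB}\oo\BB_{\dR}\cong\LL\otimes\oo\BB_{\dR}.
\end{equation}
The construction commutes with pull-back. In particular, the fiber of $M$ at $y\in D(\Kbar)$ is $M_y=\LL_y\otimes B_{\dR}^+$. We shrink $D$ so that $M$ is free.

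Next, let $\MM\subset\LL\otimes\BB_{\dR}$ be a locally free $\BB_{\dR}^+$-lattice on $D_C$. Over an affinoid perfectoid space above $D_C$, gluing $\MM$ to $\LL\otimes\BB_e$ gives a vector bundle on the relative Fargues--Fontaine curve. By the work of Kedlaya and Liu (\cite[\S\S~7, 8]{KL}; see also \cite[Theorem~II.2.19, Corollary~II.2.20]{FS}), the locus where this bundle is semistable of slope $0$ is open. On that locus, the bundle comes from a unique $\Q_p$-local system, which has a lattice \'etale locally. These statements commute with base change, so they descend to $D_C$. If $\MM_x=V\otimes B_{\dR}^+$, the locus contains $x$. After shrinking $D$, we then obtain a local system $\LL':=(\LL\otimes\BB_e)\cap\MM$ on $D_C$ such that
\begin{equation}\label{eq:mod}
\LL'\otimes\BB_e=\LL\otimes\BB_e,\qquad\LL'\otimes\BB_{\dR}^+=\MM,\qquad\LL'_x=V.
\end{equation}

We will apply this to a lattice which is stable under $\nabla$. As in \cite{Pet}, the poles of $\nabla$ are controlled by Sen weights.

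\begin{lem}\label{lem:lattice}
After we shrink $D$, there is a free $\cB$-module $M'$ with $M'[1/t]=M[1/t]$ and $M'_x=M_x$, which is stable under $\nabla$ and $G_K$.
\end{lem}
\begin{proof}
Put $V_C:=V\otimes C$. It has finitely many Sen weights. So there is $k\ge 1$ such that, for $j>k$, no nonzero $G_K$-equivariant $C$-linear map $V_C\to V_C(-j)$ exists.

We claim that $\nabla^IM\subset t^{-k}M$ for every iterated derivative $\nabla^I$. Let $j$ be minimal with $\nabla^IM\subset t^{-j}M$, and suppose $j>k$. Let $m$ be the order of $\nabla^I$ and put $J:=(T_1,\dots,T_d)$. For every $n$, the operator $\nabla^I$ induces an equivariant $C$-linear map
\[
M/(t,J^{n+m})M\to\bigl(M/(t,J^n)M\bigr)(-j).
\]
The source is an iterated extension of copies of $V_C$, and the target of copies of $V_C(-j)$. So the map is zero. As $M/tM$ is $J$-adically separated, we get $\nabla^IM\subset t^{1-j}M$. This contradiction proves the claim.

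Thus $M^0:=\sum_I\cB\cdot\nabla^IM$ is a finite $\cB$-module, stable under $\nabla$ and $G_K$, with $t^kM^0\subset M\subset M^0$. The finite $C\langle T\rangle$-module $M^0/t$ has a connection, so it is projective. Since $M^0$ is $t$-torsion free, $M^0$ is projective by the local flatness criterion. We shrink $D$ so that it is free.

The module $Q:=M^0/t^k$ is free with an integrable connection over the Tate algebra with coefficients in the Banach algebra $B_{\dR}^+/t^k$. Its formal horizontal sections have Taylor coefficients of at most exponential growth. After shrinking $D$, we therefore have a horizontal isomorphism $Q\cong Q_x\otimes_{B_{\dR}^+}\cB$ which is the identity at $x$. It is unique, hence $G_K$-equivariant. Let $M'\subset M^0$ be the inverse image of $(M_x/t^kM^0_x)\otimes\cB$. It is stable under $\nabla$ and $G_K$. By the theory of elementary divisors, $M'=\bigoplus_it^{k_i}\cB e_i$ for a basis $(e_i)$ of $M^0$ adapted to $M_x$. So $M'$ is free and $M'_x=M_x$.
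\end{proof}

\begin{prop}\label{prop:Be}
After we shrink $D$, there is a $B_e$-linear map
\[
\sigma:V\otimes B_e\to H^0(D_C,\LL\otimes\BB_e)
\]
such that, for every $y\in D(\Kbar)$, the map $s\mapsto\sigma(s)(y)$ is a $G_{K(y)}$-equivariant isomorphism $V\otimes B_e\cong\LL_y\otimes B_e$.
\end{prop}
\begin{proof}
Take $M'$ as in Lemma~\ref{lem:lattice}, and put $\MM:=(M'\otimes_{\cB}\oo\BB_{\dR}^+)^{\nabla=0}$. Locally, $\oo\BB_{\dR}^+$ is a power series ring in $d$ variables over $\BB_{\dR}^+$ with its standard connection (\cite[Proposition~6.10]{Sch1}). By Taylor's formula, $\MM$ is locally free over $\BB_{\dR}^+$ and
\begin{equation}\label{eq:flat}
\MM\otimes_{\BB_{\dR}^+}\oo\BB_{\dR}^+=M'\otimes_{\cB}\oo\BB_{\dR}^+.
\end{equation}
Combining (\ref{eq:flat}) with (\ref{eq:RH}) and taking horizontal sections gives $\MM[1/t]=\LL\otimes\BB_{\dR}$. Evaluating (\ref{eq:flat}) at $x$ gives $\MM_x=M'_x=V\otimes B_{\dR}^+$. So we obtain $\LL'$ as in (\ref{eq:mod}).

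Reducing (\ref{eq:flat}) modulo $\Fil^1$ shows that $\LL'\otimes\what{\oo}=\MM/t=(M'/t)\otimes\what{\oo}$ is free. By Proposition~\ref{prop:const}, we may assume that $\LL'$ is constant on $D_C$. The sheaf $\LL'$ is $G_K$-equivariant because $M'$ is $G_K$-stable. Hence the evaluation maps
\[
V=\LL'_x\leftarrow H^0(D_C,\LL')\to\LL'_y
\]
are $G_{K(y)}$-equivariant isomorphisms. Let $\sigma$ be the $B_e$-linear extension of the inverse of the first map. The assertion follows from (\ref{eq:mod}).
\end{proof}

\section{Main Theorem}\label{sec:main}
Let $X$ be a smooth rigid analytic variety over $K$, and $\LL$ a local system of rank $h$ on $X$.

\begin{thm}\label{thm:main}
Every $x\in X(K)$ is the center of arbitrarily small polydiscs $D\subset X$ with the following property. There is a closed nowhere dense subset $Z\subset D(C)$ such that
\[
\rho(G_{K(y)})\text{ is open in }\rho(\pi_1(D,y))\quad\text{for all }y\in D(\Kbar)\setminus Z.
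\]
If $[K:\Q_p]\ge 2^{h^2}$, then moreover $Z\cap D(K)$ has measure zero.
\end{thm}

\begin{dfn}
Let $y\in X(\Kbar)$. For all sufficiently small polydiscs $D$ centered at $y$, the Lie algebra of $\rho(\pi_1(D_C,y))$ is the same; we denote it by $\fn_y$. We call $y$ a \emph{Hilbert point} if $\fn_y\subset\Lie\rho(G_{K(y)})$.
\end{dfn}

The set $X(\Kbar)$ is dense in $X(C)$. Applying Theorem~\ref{thm:main} over all finite extensions of $K$, we obtain the following.

\begin{cor}\label{cor:dense}
The points of $X(\Kbar)$ which are not Hilbert points form a nowhere dense subset of $X(C)$. If $[K:\Q_p]\ge 2^{h^2}$, those lying in $X(K)$ are contained in a closed subset of $X(K)$ of measure zero.
\end{cor}

Let $L$ be the completion of the function field of $D$ for the Gauss norm. It is a complete discrete valuation field whose residue field has a $p$-basis of $d$ elements. So Brinon's operators $\Theta_0,\dots,\Theta_d$ are defined for $\rho|_{G_L}$. We identify the stalks of $\LL|_D$ by means of arbitrary \'etale paths.

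\begin{cor}\label{cor:Sen}
Let $D$ and $Z$ be as in Theorem~\ref{thm:main}, with $D$ sufficiently small, and let $y\in D(\Kbar)\setminus Z$. Then $\Lie\rho(I_L)=\Lie\rho(I_{K(y)})$. Hence a $\Q_p$-subspace of $\End(\LL_y)$ contains $\Theta_0,\dots,\Theta_d$ after extension of scalars if and only if it contains Sen's operator of $\LL_y$ after extension of scalars.
\end{cor}

\begin{rem}
Some condition on $[K:\Q_p]$ is needed for $K$-rational points. Consider the extension of $\Q_p^d$ by $\Q_p(1)$ on $\mathbb{G}_m^d$ given by the Kummer classes of the coordinates. Here $\dim\fn_y=d$ for all $y$. But the $p$-adic completion of $K^{\times}$ has rank $[K:\Q_p]+1$, so no $K$-rational point is a Hilbert point if $d>[K:\Q_p]+1$. The torsion points show that the exceptional set can be Zariski dense. Finally, $D$ cannot be replaced by $X$, as the ordinary residue discs of a modular curve show.
\end{rem}

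The proof of Theorem~\ref{thm:main} reduces to a statement about lines. We call a $\Q_p$-line in a Galois module \emph{potentially stable} if it is stable under an open subgroup.

\begin{prop}\label{prop:line}
Let $\mathbb{W}$ be a local system of rank $r$ on a polydisc $D$ over $K$. After we shrink $D$, there is a closed nowhere dense subset $Z\subset D(C)$ such that, for $y\in D(\Kbar)\setminus Z$, every potentially stable line in $\mathbb{W}_y$ is fixed pointwise by $\pi_1(D_C,y)$. If $[K:\Q_p]\ge r$, then $Z\cap D(K)$ has measure zero.
\end{prop}

We need two lemmas.

\begin{lem}\label{lem:fin}
Let $W$ be a $p$-adic representation of $G_K$, and let $S$ be the sum of the potentially stable $\Q_p$-lines in $W\otimes B_e$. Then $\dim_{\Q_p}S\le\dim_{\Q_p}W$.
\end{lem}
\begin{proof}
The ring $B_e$ is a principal ideal domain with unit group $\Q_p^{\times}$, and all its maximal ideals have infinite $G_K$-orbits (\cite[Th\'eor\`eme~6.5.2, Proposition~10.1.1]{FF}). Hence $\Q_p$ is the only potentially stable line in $\mathrm{Frac}(B_e)$.

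Let $s_1,\dots,s_m$ be $\Q_p$-linearly independent, and suppose that an open subgroup acts on them through characters $\chi_1,\dots,\chi_m$. We show that they are independent over $\mathrm{Frac}(B_e)$. Otherwise, take a shortest relation $\sum_ib_is_i=0$, say with $b_1=1$. Applying $g$ and subtracting, we get $g(b_i)=\chi_1(g)\chi_i(g)^{-1}b_i$ by minimality. So all $b_i$ lie in $\Q_p$, a contradiction.
\end{proof}

\begin{lem}[{cf. \cite[\S~5]{MP}}]\label{lem:zero}
Let $\cV\subset C\langle T\rangle^r$ be a $\Q_p$-subspace of finite dimension $m$. Then
\[
Z(\cV):=\{y\in D(C);\ f(y)=0\text{ for some }f\in\cV\setminus\{0\}\}
\]
is closed and nowhere dense. If $[K:\Q_p]\ge m$, then $Z(\cV)\cap D(K)$ has measure zero.
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of primitive vectors in the lattice $\{f\in\cV;|f|\le 1\}$. It is compact, so $Z(\cV)$ is closed. Let $D'\subset D_C$ be any sub-polydisc, with supremum norm $|\cdot|'$. Cover $\Sigma$ by finitely many sets $\{f;|f-f_i|'<|f_i|'\}$. Since the residue field of $C$ is infinite, some $y\in D'(C)$ satisfies $|f_i(y)|=|f_i|'$ for all $i$. No element of $\Sigma$ vanishes at $y$. Hence $Z(\cV)$ is nowhere dense.

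Put $n:=[K:\Q_p]$ and assume $n\ge m$. If $f\in\Sigma$ vanishes at $y$, then some derivative $g=\partial^If_a$ of some component $f_a$ satisfies
\begin{equation}\label{eq:simple}
g(y)=0,\qquad|\partial_ig(y)|\ge p^{-b}
\end{equation}
for some $i$ and some integer $b\ge 0$. There are countably many tuples $(a,I,i,b)$. So we fix one, and consider the set $Y$ of $y\in D(K)$ satisfying (\ref{eq:simple}) for some $f\in\Sigma$.

Let $l>b$. Modulo $p^l$ and up to $\Z_p^{\times}$, the set $\Sigma$ has $O(p^{l(m-1)})$ elements. Hence $Y$ is covered by that many sets of the form
\[
Y_g:=\{y\in D(K);\ |g(y)|\le p^{-l},\ |\partial_ig(y)|\ge p^{-b}\},\qquad |g|\le 1.
\]
Suppose that $y,y'\in Y_g$ differ only in the $i$-th coordinate, by less than $p^{-b}$. Then $|g(y)-g(y')|=|\partial_ig(y)||y_i-y'_i|$, so $|y_i-y'_i|\le p^{b-l}$. By Fubini's theorem, $Y_g$ has measure $O(p^{-ln})$, uniformly in $g$. Thus $Y$ has measure $O(p^{l(m-1-n)})$, which tends to $0$ as $l\to\infty$.
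\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:line}]
Apply \S~\ref{sec:RH} to $\mathbb{W}$, obtaining $M$ and $\sigma$. Let $S\subset\mathbb{W}_x\otimes B_e$ be as in Lemma~\ref{lem:fin}. We regard $\sigma(s)$ as an element of $M[1/t]$, and put $S_j:=\{s\in S;\sigma(s)\in t^{-j}M\}$. For $j\ge 1$, let $\cV_j$ be the image of the injection
\[
S_j/S_{j-1}\to t^{-j}M/t^{1-j}M\cong C\langle T\rangle^r.
\]
We have $\sum_j\dim\cV_j\le r$. By Lemma~\ref{lem:zero}, $Z:=\bigcup_jZ(\cV_j)$ has the required size.

Let $y\in D(\Kbar)\setminus Z$, and let $w\in\mathbb{W}_y$ span a potentially stable line. By Proposition~\ref{prop:Be}, $w=\sigma(s)(y)$ for some $s\in S$. Suppose that $s\in S_j\setminus S_{j-1}$ with $j\ge 1$. Since $w\in M_y$, the image of $s$ in $\cV_j$ is a nonzero element vanishing at $y$. This contradicts $y\notin Z$. Hence $\sigma(s)\in M$. So $\sigma(s)$ is a section of $\mathbb{W}\otimes(\BB_e\cap\BB_{\dR}^+)=\mathbb{W}$ over $D_C$, with value $w$ at $y$.
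\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $D$ so small that $\fn:=\Lie\rho(\pi_1(D_C))$ does not change under further shrinking. Then the same holds for $\fh:=\Lie\rho(\pi_1(D))=\fn+\Lie\rho(G_K)$.

We first prove
\begin{equation}\label{eq:der}
\fn\subset[\fh,\fh].
\end{equation}
Let $\lambda:\fh\to\Q_p$ be a linear form killing $[\fh,\fh]$. It is the derivative of a character of an open subgroup of $\rho(\pi_1(D))$. This character defines a local system of rank one on a smaller polydisc over a finite extension of $K$. Each of its stalks is a stable line. By Proposition~\ref{prop:line}, it is geometrically constant on a still smaller polydisc. Hence $\lambda(\fn)=0$, which proves (\ref{eq:der}).

Now apply Proposition~\ref{prop:line} to $\mathbb{W}:=\bigoplus_i\bigwedge^i\End(\LL)$, which has rank $2^{h^2}$. Let $y\in D(\Kbar)\setminus Z$. We move the base point to $y$ and put
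\[
N:=\rho(\pi_1(D_C,y)),\qquad\fd:=\Lie\rho(G_{K(y)}).
\]
Then $\fh=\fn+\fd$. The line $\det\fd\subset\mathbb{W}_y$ is Galois stable, so $N$ fixes it pointwise. In particular $N$ preserves $\fd$, and $[\fn,\fd]\subset\fd$.

Let $\xi\in\fn\setminus\fd$. By the last inclusion, $\fd+\Q_p\xi$ is stable under $\mathrm{ad}(\fd)$. So its determinant is a potentially stable line, and $N$ fixes this line pointwise too. It follows that $N$ fixes $\xi$ modulo $\fd$, and so $[\fn,\xi]\subset\fd$. Altogether we have $[\fh,\fh]\subset\fd$. By (\ref{eq:der}), $\fd=\fh$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Sen}]
We keep the notation above and take $D$ so small that $N$ is a pro-$p$ group. Let $\fg$ be the Lie algebra of the image under $\rho$ of the inverse image of $I_K$ in $\pi_1(D)$. It is normalized by $\pi_1(D)$, so the choice of paths is irrelevant. The groups $I_L$ and $I_{K(y)}$ map onto open subgroups of $I_K$. Hence it suffices to show that the Lie algebras of their images contain $\fn$, for then both equal $\fg$.

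Since $G_{K(y)}/I_{K(y)}$ is abelian, (\ref{eq:der}) gives $\fn\subset[\fd,\fd]\subset\Lie\rho(I_{K(y)})$.

By Lemma~\ref{lem:surj} and the surjectivity of $G_L\to G_K$, we have $\rho(G_L)=\rho(\pi_1(D))$. So $\rho(I_L)$ is normal in $\rho(\pi_1(D))$. By Zariski--Nagata purity, the covers corresponding to the quotient group extend to \'etale covers of $\oo_K\langle T\rangle$. They all split over $C$ on any strictly smaller polydisc. Hence $\fn\subset\Lie\rho(I_L)$. The last assertion follows from \cite[Theorem~11]{Sen} and \cite[Theorem~3.1]{Ohk}.
\end{proof}

\section{Application to abelian schemes}\label{sec:ab}
Let $k$ be a number field, and fix an embedding $\overline{k}\subset C$. Let $X$ be a smooth geometrically connected variety over $k$, $f:A\to X$ an abelian scheme, and $\LL:=R^1f_*\Q_p$. A point $y\in X(\overline{k})$ is \emph{Galois generic} if $\rho(G_{k(y)})$ is open in $\rho(\pi_1(X,y))$. By \cite{Cad}, this condition is independent of $p$ and equivalent to its adelic analogue.

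\begin{thm}\label{thm:ab}
Every Hilbert point $y\in X(\overline{k})$ is Galois generic. In particular, for every prime $p$, the points of $X(\overline{k})$ which are not Galois generic form a nowhere dense subset of $X(\C_p)$.
\end{thm}

The second assertion follows from the first by Corollary~\ref{cor:dense}. The first is not formal, because $\fn_y$ can be much smaller than the global geometric monodromy algebra. It can even project to zero in some simple factors.

Fix a Hilbert point $y$ and a field isomorphism $C\cong\C$. Put $H:=H^1(A_y(\C),\Q)$ and $V:=H\otimes\Q_p=\LL_y$. Let $\bG$ be the Mumford--Tate group of $H$, and $\bM$ the identity component of the Zariski closure of the topological monodromy. Let $\bP$ be the Zariski closure of $\rho(G_{k(y)})$. We enlarge $k$ so that $y$ is rational and $\bP$ is connected, and we let $K$ be the closure of $k$ in $C$. We use the following known results.
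\begin{enumerate}
\item[(a)] The group $\bM$ is semisimple and is normalized by $\bG$ (\cite[\S~5]{And}).
\item[(b)] The group $\bP$ is contained in $\bG_{\Q_p}$ (\cite{Del}), and the Galois image is open in $\bP(\Q_p)$ (\cite{Bog}). Moreover, $\bP$ is reductive, and its commutant in $\End(V)$ is spanned by endomorphisms of $A_y$ (\cite{Fal}).
\item[(c)] The de Rham comparison isomorphism matches the \'etale and de Rham components of Hodge tensors on $H$ (\cite{Bla}).
\item[(d)] For a set of places of density one, Frobenius generates a Zariski dense subgroup of a maximal torus of $\bP$ (Serre; see \cite[\S~3]{Chi}). At a place of good reduction not dividing $2p$, the geometric conjugacy class of Frobenius in $\bG$ is defined over $\Q$ (\cite[Theorem~1.1]{KZ}).
\end{enumerate}

For a Galois stable subspace $W$ of a tensor construction $\mathsf{T}(V)$, we put
\[
W_{\C}:=D_{\dR}(W|_{G_K})\otimes_K\C\subset\mathsf{T}(H)\otimes\C.
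\]
Put $\fm:=\Lie\bM\otimes\Q_p$. By (a), the orthogonal projectors of $\End(H)$ onto the $\Q$-simple factors of $\Lie\bM$, for the trace form, are Hodge tensors. By (c), we therefore have $\fm_{\C}=\Lie\bM\otimes\C$, compatibly with the decomposition into $\Q$-simple factors.

\begin{lem}\label{lem:fixed}
Let $W$ be as above and assume that $\fn_y$ kills $W$. If $w\in\Fil^iW_{\C}$, then $\bM(\C)w\subset\Fil^i(\mathsf{T}(H)\otimes\C)$.
\end{lem}
\begin{proof}
On a small polydisc $D$ centered at $y$, the space $W$ extends to a local subsystem of $\mathsf{T}(\LL)$ which is pulled back from $K$. The relative comparison theorem (\cite[Theorem~8.8]{Sch1}) then gives a horizontal filtered map
\[
D_{\dR}(W|_{G_K})\otimes_K\oo_D\to\mathsf{T}(H^1_{\dR}(A/X))|_D.
\]
Hence the formal horizontal section through $w$ lies in $\Fil^i$. By analytic continuation, the complex flat section through $w$ lies in $\Fil^i$ on the whole universal cover of $X(\C)$. So all monodromy translates of $w$ lie in $\Fil^i$, and we pass to the Zariski closure.
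\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
By (b), it suffices to prove $\bM_{\Q_p}\subset\bP$. Put $\fa:=\Lie\bP\cap\fm$. Since $y$ is a Hilbert point, we have $\fn_y\subset\fa$.

By (a), the Hodge grading on $\fm_{\C}$ is given by a cocharacter $\mu$ of $\bM^{\mathrm{ad}}_{\C}$. It is nontrivial on each $\Q$-simple factor. Otherwise the monodromy on that factor would preserve a lattice and a definite form, and would be finite. Let $\fs$ be a simple factor of $\fm_{\C}$ on which $\mu$ is nontrivial. We claim that $\fs\subset\fa_{\C}$.

As $\bP$ is reductive, there is a Galois invariant projector $e\in\End(\fm)$ onto $\fa$. It is killed by $\fn_y$. By Lemma~\ref{lem:fixed}, the span $U$ of $\bM(\C)e_{\C}$ lies in $\Fil^0\End(\fm_{\C})$. The Hodge weights on $U$ are therefore non-negative. Their sum is zero, because $\bM$ is semisimple. So $\mu$ acts trivially on $U$, and hence so does $\fs$. Thus $\fa_{\C}$ is stable under $\mathrm{ad}(\fs)$. As $\fs$ is simple, either $\fs\subset\fa_{\C}$ or $[\fs,\fa_{\C}]=0$.

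In the second case, $\fs\subset\fz_{\C}$, where $\fz$ is the centralizer of $\fa$ in $\fm$. The subspace $\fz$ is Galois stable and is killed by $\fn_y$. Apply Lemma~\ref{lem:fixed} to a nonzero vector of $\Fil^1\fs$. Its orbit spans $\fs$, so $\fs\subset\Fil^1$. This is impossible, since the weights on $\fs$ sum to zero. The claim follows.

The largest ideal contained in a given subspace commutes with extension of scalars. So the claim shows that $\bP_{\overline{\Q}_p}$ contains an absolutely simple factor of each $\Q$-simple factor of $\bM$. Since $\bG$ is defined over $\Q$ and contains $\bP$, we get $\bM\subset\bG$. The simple factors of $\bM_{\overline{\Q}}$ are then normal in $\bG_{\overline{\Q}}$.

Choose a Frobenius element with both properties in (d), and let $\gamma\in\bG(\overline{\Q})$ be conjugate to it. Consider the simple factors of $\bM_{\overline{\Q}}$ which have a maximal torus inside the Zariski closure of $\gamma^{\Z}$. This set of factors depends only on the conjugacy class of $\gamma$, so it is stable under $G_{\Q}$. It includes every factor contained in $\bP$. Hence it consists of all the factors. Therefore $\bP$ contains a maximal torus of $\bM_{\Q_p}$, and $\bP$ has maximal rank in the connected reductive group $\bP':=\bP\cdot\bM_{\Q_p}$.

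By the theorem of Borel and de Siebenthal (\cite{BdS}), $\bP$ is the identity component of the centralizer in $\bP'$ of the center of $\bP$. By (b), this center lies in the span of the endomorphisms of $A_y$. So it commutes with $\bG$, hence with $\bP'$. We conclude that $\bP=\bP'$.
\end{proof}

\end{document}
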